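\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Nm}{{\rm N}}
\newcommand{\hgt}{{\rm h}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\heading}[2]{\vspace{5mm}\begin{center}#1. {\it #2}\end{center}\vspace{2mm}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\begin{center}
{\bf Primitive divisors of linear recurrences of arbitrary order}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3mm}

\begin{center}
{\it Abstract}
\end{center}

We show that the first $N$ terms of a simple, torsion-free linear recurrence of any order, not of Lucas type, have at least $N-o(N)$ primitive divisors between them. Using the recently announced $abc$ inequality, we also show that all large terms of a binary recurrence such as $2^n-3$ can be given distinct prime divisors, and that at most $C(r)\,s\log s$ terms of any non-degenerate recurrence of order $r$ are composed of $s\ge2$ given primes.

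\begin{center}
\rule{5.0cm}{0.3mm}
\end{center}

\heading{1}{Introduction}

The primitive divisor problem is settled for Lucas and Lehmer sequences. Here we ask how much of the answer survives for other linear recurrences, where there is no cyclotomic factorization to work with.

By a {\it recurrence of order} $r$ we mean a sequence of integers $(u_n)_{n\ge0}$ whose minimal polynomial lies in $\bbZ[X]$, is monic of degree $r$, and has non-zero constant term. Let $\rho_1,\ldots,\rho_s$ be its distinct roots. We always assume that $s\ge2$. The recurrence is {\it simple} if $s=r$, and {\it non-degenerate} if no quotient $\rho_i/\rho_j$ with $i\ne j$ is a root of unity. It is {\it torsion-free} if the group generated by these quotients is torsion-free. A prime is a {\it primitive divisor} of $u_n\neq0$ if it divides $u_n$ and no earlier non-zero term. For a finite set $S$ of primes, an {\it $S$-unit} is a non-zero integer with no prime factor outside $S$.

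A simple torsion-free recurrence can be written as $u_n=\rho_1^nF(\gamma_1^n,\ldots,\gamma_g^n)$, where $\gamma=(\gamma_1,\ldots,\gamma_g)$ is a basis of the group of quotients and $F$ is a Laurent polynomial over $\Qbar$. We say that it is {\it of Lucas type} if every irreducible factor of $F$ is, up to a monomial, a binomial $X^v-\theta$ with $\gamma^v$ and $\theta$ multiplicatively dependent. Such sequences are built from factors $\eta^k-\zeta$, with $\zeta$ a root of unity, and these are the subject of the classical theory \cite{Sch1,Sch2}. The sequences $2^n-3$ and $1+2^n+3^n$, and the Tribonacci numbers, are simple and torsion-free but not of Lucas type.

After the work of Zsigmondy, Carmichael and Schinzel \cite{Sch1}, Stewart \cite{Stew} gave an explicit absolute bound beyond which every Lucas or Lehmer number has a primitive divisor. Voutier \cite{Vout} lowered it to $30\,030$, and Bilu, Hanrot and Voutier \cite{BHV} reached the exact value $30$. So the first $N$ terms of such a sequence have at least $N-30$ prime divisors, and at most $|S|+30$ of its terms are $S$-units.

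The results for other recurrences are much weaker. Shparlinski \cite{Shp} proved that the first $N$ terms have $\gg N/\log N$ prime divisors; see also \cite[Chapter~6]{EPSW}. For order two, Murty, S\'eguin and Stewart \cite{MSS} obtained $(1-1/\sqrt2-o(1))N$. For a simple non-degenerate recurrence, the theorem of Evertse, Schlickewei and Schmidt \cite{ESS} bounds the number of $S$-units among the terms by an exponential function of $|S|$.

Our first result gives, in every order, the asymptotic lower bound that a primitive divisor theorem would give.

\begin{theorem}\label{thm:count}
Let $(u_n)$ be simple, torsion-free and not of Lucas type. There is a set $B$ of positive integers of density one, and there are distinct primes $p_n$, $n\in B$, with $p_n\mid u_n$. In particular, the first $N$ terms have at least $N-o(N)$ primitive divisors between them.
\end{theorem}

The proof uses only published results. The next three theorems have no exceptional set of density zero, and they need one further input: an $abc$ inequality for several terms. We take it from Baccetti \cite[Theorem~2.1]{Bac}, who derives it from OpenAI's proof of Vojta's conjecture \cite{OAI}. Both are preprints of December 2026, reported to be formalized in Lean. We state the inequality in Section~5.1 and use it as given. Theorems~\ref{thm:all}, \ref{thm:binary} and~\ref{thm:uniform} depend on it.

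\begin{theorem}\label{thm:all}
Let $(u_n)$ be as in Theorem~$\ref{thm:count}$ and let $0<\varepsilon<1$.

\noindent
{\rm (i)} For all large $N$ there are distinct primes $p_n\mid u_n$, one for every $n$ with $\varepsilon N\le n\le N$.

\noindent
{\rm (ii)} There is a constant $C$ such that, for every finite set $S$ of primes, $u_n$ is an $S$-unit for at most $(1+\varepsilon)|S|+C$ indices $n$.
\end{theorem}

For order two we come closer to Zsigmondy's theorem.

\begin{theorem}\label{thm:binary}
Let $u_n=a\rho_1^n+b\rho_2^n$ be a recurrence of order two with $a/b$ and $\rho_1/\rho_2$ multiplicatively independent.

\noindent
{\rm (i)} There are distinct primes $p_n\mid u_n$, one for every sufficiently large $n$. Hence at most $|S|+C$ terms are $S$-units, with $C$ independent of $S$.

\noindent
{\rm (ii)} Let $0<\varepsilon<1$. For all large $N$, the terms $u_n$ with $\varepsilon N\le n\le N$ can be ordered so that each has a prime factor dividing none of its predecessors. In particular, they are multiplicatively independent.
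\end{theorem}

The bounds in \cite{Stew,Vout,BHV} do not depend on the sequence. At the price of a logarithm, this uniformity extends to all non-degenerate recurrences, simple or not.

\begin{theorem}\label{thm:uniform}
For each $r$ there is a constant $C(r)$ such that every non-degenerate recurrence of order $r$ has the following properties.

\noindent
{\rm (i)} For every finite set $S$ of primes, $u_n$ is an $S$-unit for at most $C(r)(|S|+1)\log(|S|+2)$ indices $n$.

\noindent
{\rm (ii)} The non-zero members of any $N$ consecutive terms have at least $N/C(r)-1$ distinct prime divisors between them.
\end{theorem}

A determinant argument, of the kind used by Shparlinski, shows that a recurrence has $O(x/\log q)$ zeros modulo a prime power $q$ in an interval of length $x\ge\log q$. The main tool for Theorems~\ref{thm:count}--\ref{thm:binary} saves a power of $x/\log q$, however small this ratio is, once the zeros lying in a progression of small difference are set aside.

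\begin{theorem}\label{thm:zeros}
Let $L$ be a number field and let $w_n=a_1\alpha_1^n+\cdots+a_e\alpha_e^n$, where $e\ge2$ and $a_i,\alpha_i\in L^\times$. Suppose that the $\alpha_i$ are distinct and generate a torsion-free group. Let $\fp$ be a prime ideal at which all $a_i$ and $\alpha_i$ are units, let $j$ be a positive integer, and put $\Lambda=j\log\Nm\fp$ and $\kappa=(2e)^{-e}$. Let $x\ge\Lambda$ and $D>0$.

Let $Z$ be a set of integers in an interval of length $x$. Suppose that every $n\in Z$ satisfies $\ord_\fp w_n\ge j$, and that there are no $n\in Z$ and positive integer $d\le D$ with $\ord_\fp w_{n+td}\ge\kappa j$ for all $t\in\bbZ$. Then
\[
|Z|\le C\left(1+\frac xD\right)^{1/e^2}\left(\frac x\Lambda\right)^{1-1/e^2},
\]
where $C$ depends only on $L$ and the $\alpha_i$.
\end{theorem}

To apply this we divide the terms into two classes. A term with a very large prime power factor keeps that prime for itself, by the gcd theorem of Levin \cite{Lev}. Any other term is made up of many small prime powers, and Theorem~\ref{thm:zeros} shows that such terms involve far more primes than there are terms. Hall's marriage theorem then supplies the $p_n$, as it does in work on Grimm's conjecture.

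We do not prove that every large term has a primitive divisor in the natural order. To our knowledge this is open even for $2^n-3$. It is false if one assumes only non-degeneracy. Let $t_n=(1+\sqrt3)^n+(1-\sqrt3)^n$ and
\[
u_n=t_{3n}+3\cdot2^nt_n .
\]
The four roots $(1\pm\sqrt3)^3$ and $2(1\pm\sqrt3)$ have distinct absolute values. The identities $t_n^3=t_{3n}+3(-2)^nt_n$ and $t_{n-1}t_{n+1}=t_n^2+12(-2)^{n-1}$ give $u_n=t_n^3$ for even $n$ and $u_n=t_{n-1}t_nt_{n+1}$ for odd $n$. So no term of even index $n\ge2$ has a primitive divisor. Here the group of quotients contains $-1$.

Throughout, $\hgt$ is the absolute logarithmic height. For a prime ideal $\fp$ of a number field $L$ we put $\lambda_\fp(z)=\ord_\fp(z)\log\Nm\fp$. We often use Liouville's inequality in the form
\begin{equation}\label{eq:liou}
\sum_\fp\max(0,\lambda_\fp(z))\le[L:\bbQ]\,\hgt(z)\qquad(z\in L^\times).
\end{equation}

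\heading{2}{Zeros Modulo Prime Powers}

In this section $\cO$ is the local ring of $L$ at $\fp$. For real $\tau>0$ we write $\fp^\tau$ for the set of elements of $\cO$ of order at least $\tau$. The order of a vector in a free $\cO$-module is the least order of a coordinate.

We use Theorem~1.1 of \cite{ESS}. It states that if $c_1,\ldots,c_m\in\Qbar^\times$ and $G$ is a subgroup of $(\Qbar^\times)^m$ of rank at most $k$, then the number of solutions in $G$ of $c_1x_1+\cdots+c_mx_m=1$ with no vanishing subsum is bounded in terms of $m$ and $k$. The next lemma transfers this to congruences with small exponents.

\begin{lemma}\label{lem:colour}
Let $\chi_1,\ldots,\chi_m:\bbZ^k\to L^\times$ be homomorphisms. There are $c,C>0$, depending only on $L$ and the $\chi_i$, with the following property. Suppose that the $\chi_i$ take values in $\cO^\times$, that $c_1,\ldots,c_m\in\cO^\times$, and that $\Lambda=j\log\Nm\fp$ with $j\ge1$. Then the solutions $\delta\in\bbZ^k$ of
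\[
\sum_ic_i\chi_i(\delta)\equiv0\pmod{\fp^j},\qquad|\delta|_\infty\le c\Lambda,
\]
can be divided into at most $C$ classes so that, whenever $\delta$ and $\delta'$ are in the same class, each $i$ has some $i'\ne i$ with $\chi_i(\delta-\delta')=\chi_{i'}(\delta-\delta')$.
\end{lemma}

\begin{proof}
We may assume that there is a solution, so that $m\ge2$, and that $c\Lambda\ge1$. Let $M=(\chi_i(\delta))$ have one row for each solution. Its minors have height $O(c\Lambda)$. By (\ref{eq:liou}), if $c$ is small then every non-zero minor has order less than $j$.

Choose a non-singular square submatrix $M_0$ of maximal size, with rows $I$ and columns $J$. Let ${\bf c}=(c_i)$. Subtract $M_0^{-1}(M{\bf c})_I$ from the coordinates of ${\bf c}$ in $J$, and call the result $\tilde{\bf c}$. The correction has order at least $j-\ord_\fp\det M_0>0$, so all $\tilde c_i$ are non-zero. The rows $I$ annihilate $\tilde{\bf c}$ and span the row space of $M$. Hence every solution satisfies the equation $\sum\tilde c_i\chi_i(\delta)=0$.

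For each solution, partition this sum into minimal vanishing subsums. Each has at least two terms. By \cite{ESS}, there are $O(1)$ possibilities for the quotients $\chi_i(\delta)/\chi_{i'}(\delta)$ with $i,i'$ in the same subsum. Classify the solutions by the partition and these quotients.
\end{proof}

\heading{2.1}{Proof of Theorem~$\ref{thm:zeros}$}

Put $z_n=(\alpha_1^n,\ldots,\alpha_e^n)\in\cO^e$. Let $\ell(z)=\sum a_iz_i$, and let $E$ be the diagonal matrix with entries $\alpha_i$. Thus $w_n=\ell(z_n)$ and $z_{n+b}=E^bz_n$. Put $m=e^2$ and
\[
\tau_k=(2e)^{k+1-e}j\qquad(0\le k\le e-1).
\]
For a direct summand $U$ of $\cO^e$ of rank $k$, let
\[
Z_U=\{n\in Z:z_n\in U+\fp^{\tau_k}\cO^e\},
\]
and let $f_k$ be the largest value of $|Z_U|$. Then $f_0=0$. Taking $U=\ker\ell$ shows that $f_{e-1}=|Z|$. So it is enough to prove, for $1\le k\le e-1$, that
\begin{equation}\label{eq:step}
f_k\le2^{m+1}f_{k-1}\qquad\mbox{or}\qquad f_k^m\ll(1+x/D)(x/\Lambda)^{m-1}.
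\end{equation}
Fix $U$ with $|Z_U|=f_k$, and suppose that the first alternative fails.

\heading{2.1.1}{Exact translates}

Given $(n_1,\ldots,n_m)\in Z_U^m$ and a set $J$ of subscripts, let $U_J$ be the intersection of $\cO^e$ with the $L$-span of the $z_{n_l}$, $l\in J$. Call the tuple {\it generic} if
\[
z_{n_i}\notin U_J+\fp^{\tau_{k-1}}\cO^e
\]
for every $i$ and every $J\subseteq\{1,\ldots,i-1\}$ with $|J|<k$. When the $n_i$ are chosen in turn, at most $2^mf_{k-1}$ values are forbidden at each step. So there are at least $(f_k/2)^m$ generic tuples.

We claim that for a generic tuple and a set $J$ of $k$ subscripts,
\begin{equation}\label{eq:transl}
|\{b\in\bbZ:n_l+b\in Z_U\mbox{ for all }l\in J\}|\le1+2x/D.
\end{equation}

Take the vectors $z_{n_l}$, $l\in J$, in increasing order of $l$. Each has order less than $\tau_{k-1}$ in the quotient of $\cO^e$ by the saturated span of the earlier ones. So their exterior product has order $\nu<k\tau_{k-1}<\tau_k/2$. Choose $y_l\in U$ congruent to $z_{n_l}$ modulo $\fp^{\tau_k}$. The exterior product of the $y_l$ also has order $\nu$, and therefore
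\begin{equation}\label{eq:span}
\fp^\nu U\subseteq\sum_{l\in J}\cO y_l .
\end{equation}

Put $U'=U+\fp^{\tau_k/2}\cO^e$. Since $\ell(y_l)\in\fp^{\tau_k}$, (\ref{eq:span}) gives $\ell(U')\subseteq\fp^{\tau_k/2}$. If $b$ is counted in (\ref{eq:transl}), each $E^by_l$ has order at least $\tau_k$ in the free module $\cO^e/U$. By (\ref{eq:span}), $E^bU'\subseteq U'$. These two modules have the same finite index in $\cO^e$, so they are equal.

The integers $b$ with $E^bU'=U'$ form a group $d\bbZ$ with $d\ge1$. For $n\in Z_U$ and $t\in\bbZ$ we have $z_{n+td}\in U'$, so $\ord_\fp w_{n+td}\ge\tau_k/2\ge\kappa j$. The hypothesis on $Z$ now gives $d>D$. Since $|b|\le x$, (\ref{eq:transl}) follows.

\heading{2.1.2}{Approximate translates}

Let $y=1+[c\Lambda]$, with $c$ small enough for the two applications of Lemma~\ref{lem:colour} that follow. First take $\chi_i(\delta)=\alpha_i^\delta$ on $\bbZ$. No $\alpha_i/\alpha_{i'}$ with $i\ne i'$ is a root of unity, so each class has one element. Hence any $y$ consecutive integers include $O(1)$ elements of $Z$.

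For a generic tuple, write $n_i-n_1=yq_i+\delta_i$ with $0\le\delta_i<y$. There are $O((x/\Lambda)^{m-1})$ possible vectors $(q_i)$. For any $e$ subscripts $i_1<\cdots<i_e$, the determinant of the vectors $z_{n_{i_l}}$ lies in $\fp^j$, because $\ell$ has unit coefficients and maps each of them into $\fp^j$. Expanding it and dividing by $(\alpha_1\cdots\alpha_e)^{n_1}$, we obtain
\[
\sum_\sigma c_\sigma\chi_\sigma(\delta_{i_1},\ldots,\delta_{i_e})\equiv0\pmod{\fp^j},
\qquad\chi_\sigma(b_1,\ldots,b_e)=\prod_l\alpha_{\sigma(l)}^{b_l}.
\]
Here $\sigma$ runs over the permutations of $1,\ldots,e$, and the units $c_\sigma$ depend only on the $q_{i_l}$. Apply Lemma~\ref{lem:colour} for each vector $(q_i)$ and each choice of subscripts, and take the common refinement. This divides the generic tuples into $O((x/\Lambda)^{m-1})$ classes.

Give the group generated by the $\alpha_i$ a total order compatible with multiplication. If $b_1,\ldots,b_e$ are distinct, then $\chi_\sigma(b_1,\ldots,b_e)$ is largest for exactly one $\sigma$, the one that orders the $\alpha_{\sigma(l)}$ in the same way as the $b_l$. Indeed, removing an inversion strictly increases the product. So if $(n_i)$ and $(n_i')$ are in the same class, no $e$ of the numbers $\delta_i-\delta_i'$ are distinct. The $m$ differences $n_i'-n_i$ therefore take at most $e-1$ values, and some value $b$ is taken at least $k$ times.

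Fix $(n_i)$. By (\ref{eq:transl}), there are $O(1+x/D)$ possibilities for $b$ together with a subscript $l$ such that $n_l'=n_l+b$. Once $n'_l$ is known, every other $n_i'$ lies in a known interval of length $2y$, and so has $O(1)$ possibilities. Thus each class has $O(1+x/D)$ members. There are at least $(f_k/2)^m$ generic tuples, so the second alternative in (\ref{eq:step}) holds. This proves Theorem~\ref{thm:zeros}.

\heading{3}{Preliminaries to the Proofs of Theorems~$\ref{thm:count}$--$\ref{thm:binary}$}

Let $(u_n)$ be as in Theorem~\ref{thm:count}. In Sections 3--5, implied constants may depend on the sequence. We write $\gamma^n$ for $(\gamma_1^n,\ldots,\gamma_g^n)$, and similarly $X^k$.

We begin by selecting one factor of $u_n$. A theorem of Ritt and Gourin \cite{Ritt,Gou} states that if $F_0$ is irreducible over $\Qbar$ and has at least three terms, then the number of irreducible factors of $F_0(X^k)$ is bounded independently of $k$. If $F$ has such a factor $F_0$, choose $k$ to maximize this number, let $f$ be an irreducible factor of $F_0(X^k)$, and replace each $\gamma_i$ by a $k$-th root. Otherwise all irreducible factors of $F$ are binomials $X^v-\theta$, and for one of them $\gamma^v$ and $\theta$ are independent. In that case replace $\gamma$ by $\gamma^v$.

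Either way we obtain multiplicatively independent numbers $\gamma_1,\ldots,\gamma_g$ and a sequence
\[
w_n=f(\gamma^n)=a_1\alpha_1^n+\cdots+a_e\alpha_e^n
\]
such that $u_n$ is the product of $w_n$ and another power sum. The $a_i$ are non-zero, the $\alpha_i$ are distinct monomials in $\gamma$, and one of the following holds.
\begin{itemize}
\item[(I)] $f(X^k)$ is irreducible over $\Qbar$ for all $k\ge1$. In particular, $f$ is not a binomial.
\item[(II)] $g=1$ and $f=X-\theta$, with $\gamma$ and $\theta$ multiplicatively independent.
\end{itemize}

For $I\subseteq\{1,\ldots,e\}$ put $w_n^I=\sum_{i\in I}a_i\alpha_i^n$. Suppose that $|I|\ge2$ and that the quotients $\alpha_i/\alpha_l$ with $i,l\in I$ generate a cyclic group, with generator $\xi$. Factoring a polynomial in one variable gives
\begin{equation}\label{eq:cyc}
w_n^I=a\alpha^n\prod_l(\xi^n-\theta_l)
\end{equation}
with non-zero constants $a,\alpha,\theta_l$.

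Let $L$ be a Galois number field containing all the finitely many numbers introduced so far. Choose a finite set $T$ of rational primes, containing $2$ and the primes ramified in $L$, outside which all these numbers are units. A prime ideal $\fp$ is {\it good} if it lies above a prime $p\notin T$. By enlarging $T$ we ensure that $\fp\mid w_n$ implies $p\mid u_n$ for good $\fp$. Sums over $\fp$ in Sections 3, 4, 5.2 and 5.3 run over good primes.

Put $P_n=(a_1\alpha_1^n:\cdots:a_e\alpha_e^n)$. Its height is a finite sum of maxima of affine functions of $n$. So for large $n$ it is an affine function of $n$, with slope $\hgt(\alpha_1:\cdots:\alpha_e)>0$. By this and the Skolem--Mahler--Lech theorem, we can fix $n_0$ so that, for $n\ge n_0$, $\hgt(P_n)$ is strictly increasing, $u_n\ne0$, and $w_n^I\neq0$ for all non-empty $I$.

We need three known consequences of the Subspace Theorem.

\begin{lemma}\label{lem:known}
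{\rm (i)} There is $c_1>0$ such that $\sum_\fp\lambda_\fp(w_n)\ge c_1n$ for large $n$.

\noindent
{\rm (ii)} Let $f_1,f_2$ be coprime Laurent polynomials in $k$ variables over $L$, with coefficients integral at good primes. Let $G$ be a finitely generated subgroup of $(L^\times)^k$ whose coordinates are units at good primes, and let $\varepsilon>0$. Then
\[
\sum_\fp\min(\lambda_\fp(f_1(z)),\lambda_\fp(f_2(z)))\le\varepsilon\max_i\hgt(z_i)
\]
for all $z\in G$ outside a finite union of translates of proper algebraic subgroups.

\noindent
{\rm (iii)} If $k=2$ and $f_i=X_i-1$, this inequality holds for all but finitely many $z\in G$ with multiplicatively independent coordinates.
\end{lemma}

\begin{proof}
Part (i) follows from Evertse's lower bound for sums of $S$-units \cite[Theorem~2]{Ev} and the product formula. Part (ii) is \cite[Theorem~1.2]{Lev}. That theorem is stated for polynomials that do not both vanish at the origin, which can be arranged by a monomial change of variables and multiplication by monomials. Part (iii) is due to Corvaja and Zannier \cite{CZ}.
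\end{proof}

If $z$ has multiplicatively independent coordinates, a translate of a proper algebraic subgroup contains at most one power $z^t$. So the sum in (ii), evaluated at $z^t$, is $o(t)$.

\begin{lemma}\label{lem:gcd}
Uniformly for $n_0\le m<n$ and $\sigma\in{\rm Gal}(L/\bbQ)$,
\[
\sum_\fp\min(\lambda_\fp(w_n),\lambda_\fp(\sigma w_m))=o(n).
\]
\end{lemma}

\begin{proof}
Suppose that the sum exceeds $\varepsilon n$ for some $\sigma$ and infinitely many pairs $(n,m)$. By (\ref{eq:liou}), $m\gg\varepsilon n$. Apply Lemma~\ref{lem:known}(ii) to $f(X)$ and $f^\sigma(Y)$ at the points $(\gamma^n,\sigma\gamma^m)$. The pairs that give points in one translate of a proper subgroup lie on a line. So infinitely many of our pairs have the form $(n_1+at,m_1+bt)$ with fixed $a,b>0$.

After passing to a subprogression, we may assume that the $\gamma_i^a$ and $\sigma\gamma_i^b$ generate a torsion-free group $\Delta$. Let $z$ be a basis of $\Delta$. Then
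\[
w_{n_1+at}=f_1(z^t),\qquad\sigma w_{m_1+bt}=f_2(z^t),
\]
with $f_1,f_2$ in the Laurent polynomial ring $\Qbar[\Delta]$. By Lemma~\ref{lem:known}(ii), $f_1$ and $f_2$ have a common factor. We show that $\hgt(P_n)=\hgt(P_m)$ along the line, which is impossible for $n>m\ge n_0$.

In case (I), let $\Delta_1$ be the group generated by the $\gamma_i^a$, and let $\Delta_1'$ be its saturation in $\Delta$. Identify $\Qbar[\Delta_1]$ with $\Qbar[X^{\pm1}]$, so that $f_1=f(\gamma^{n_1}X)$. For some $k$ we have $\Qbar[\Delta_1']\subseteq\Qbar[X^{\pm1/k}]$, and $f_1$ is irreducible in the larger ring. As $\Delta_1'$ is a direct factor of $\Delta$, $f_1$ is irreducible in $\Qbar[\Delta]$. So is $f_2$, and hence $f_1/f_2$ is a monomial. Thus $P_n$ and $\sigma P_m$ agree up to the order of their coordinates, and they have the same height.

In case (II), $f_1$ and $f_2$ are binomials. Since they have a common factor, there are non-zero integers $k,l$ with $(\gamma^n/\theta)^k=\sigma(\gamma^m/\theta)^l$ along the line. In particular $\gamma^{ak}=\sigma\gamma^{bl}$, so $\sigma$ acts on the quotient of $L^\times\otimes\bbQ$ by the span of $\gamma$. There the class of $\theta$ is non-zero and is an eigenvector with eigenvalue $k/l$. Since $\sigma$ has finite order, $|k|=|l|$. So $\hgt(\gamma^n/\theta)=\hgt(\gamma^m/\theta)$, as required.
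\end{proof}

A {\it layer} of $w_n$ is a pair $(\fp,j)$ with $\fp$ good and $1\le j\le\ord_\fp w_n$. Its {\it weight} is $\log\Nm\fp$ and its {\it depth} is $\Lambda=j\log\Nm\fp$. It is {\it periodic} if there is a positive integer $d\le\Lambda^{3/4}n^{1/4}$ with $\ord_\fp w_{n+td}\ge\kappa j$ for all $t\in\bbZ$. Otherwise it is {\it regular}. Put $\vartheta=1/(4e^2)$.

\begin{lemma}\label{lem:layers}
{\rm (i)} If $x\ge\Lambda=j\log\Nm\fp$, then $(\fp,j)$ is a regular layer of $w_n$ for $O((x/\Lambda)^{1-\vartheta})$ integers $n\in[x,2x]$.

\noindent
{\rm (ii)} The periodic layers of $w_n$ have total weight $o(n)$.
\end{lemma}

\begin{proof}
(i) Apply Theorem~\ref{thm:zeros} with $D=\Lambda^{3/4}x^{1/4}$.

(ii) Let $\xi,\xi'\in L^\times$ be fixed, multiplicatively independent, and units at good primes. We first note that, for good $\fp$,
\begin{equation}\label{eq:sqrt}
\min(\lambda_\fp(\xi^d-1),\lambda_\fp(\xi'^d-1))\ll\sqrt d .
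\end{equation}
Let $\nu\ge1$ be the smaller of the two orders, and write $d=p^kd_0$ with $p\nmid d_0$. Since $p$ is odd and unramified, $\nu>k$ and $\xi^{d_0}\equiv\xi'^{d_0}\equiv1$ modulo $\fp^{\nu-k}$. The congruence $X^{d_0}\equiv1$ has at most $d_0$ solutions to this modulus. By the box principle, $\xi^a\xi'^b\equiv1$ for some $(a,b)\ne(0,0)$ with $|a|,|b|\le\sqrt d$. Now (\ref{eq:sqrt}) follows from (\ref{eq:liou}) and $k\log\Nm\fp\ll\log d$.

For each $\fp$ that occurs, take its deepest periodic layer $(\fp,j)$, with depth $\Lambda_\fp$ and difference $d$. It suffices to show that $\sum\Lambda_\fp=o(n)$.

Among the numbers $\kappa j(2e)^{-k}$, $0\le k\le e^2$, choose $\mu$ so that no $\ord_\fp(\alpha_i^d-\alpha_l^d)$ lies in $[\mu/(2e),\mu)$. Partition $\{1,\ldots,e\}$ according to the class of $\alpha_i^d$ modulo $\fp^\mu$. For each block $I$ let $\beta_I$ be one of its $\alpha_i^d$. Then $\sum_Iw_n^I\beta_I^t\in\fp^\mu$ for all $t$. Taking a linear combination of these congruences gives
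\[
w_n^I\prod_{I'\ne I}(\beta_I-\beta_{I'})\in\fp^\mu,
\]
so $\ord_\fp w_n^I\ge\mu/2$. In particular every block has at least two elements. Fix a block $I$.

If the quotients $\alpha_i/\alpha_l$ with $i,l\in I$ include two independent ones, (\ref{eq:sqrt}) gives $\Lambda_\fp\ll\sqrt d$. Otherwise (\ref{eq:cyc}) applies. Then $\xi^d\equiv1$ modulo $\fp^\mu$, and $\lambda_\fp(\xi^n-\theta_l)\gg\Lambda_\fp$ for some $l$. It follows that $\lambda_\fp(\theta_l^d-1)\gg\Lambda_\fp$. If $\xi$ and $\theta_l$ are independent, we again have $\Lambda_\fp\ll\sqrt d$.

In both situations, $d\le\Lambda_\fp^{3/4}n^{1/4}$ gives $d\ll n^{2/5}$. Also $\Lambda_\fp\ll\lambda_\fp(\alpha_i^d-\alpha_l^d)$ for some $i\ne l$. By (\ref{eq:liou}), these primes contribute $\ll\sum_{d\ll n^{2/5}}d\ll n^{4/5}$ in all.

There remains the possibility that $\xi$ and $\theta_l$ are dependent. This cannot happen in case (II). In case (I), write $\xi=\gamma^v$. Then $f$ is coprime to the binomial $X^v-\theta_l$, and
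\[
\Lambda_\fp\ll\min(\lambda_\fp(w_n),\lambda_\fp(\xi^n-\theta_l)).
\]
There are finitely many pairs $(\xi,\theta_l)$, so these primes contribute $o(n)$ by Lemma~\ref{lem:known}(ii).
\end{proof}

\heading{4}{Proof of Theorem~$\ref{thm:count}$}

Fix $0<\eta<1/4$ and let $N$ be large. Let $A$ be a set of integers in $[\eta N,N]$, and let $\omega(A)$ be the number of primes dividing $\prod_{n\in A}u_n$.

Call $n$ {\it heavy} if $\lambda_\fp(w_n)>\eta n$ for some good $\fp$, and {\it light} otherwise. To each heavy $n$ attach the prime below one such $\fp$. Suppose that $m<n$ in $A$ received the same prime. The two prime ideals are conjugate, so for some $\sigma$ and $\fp$ we would have
\[
\min(\lambda_\fp(w_n),\lambda_\fp(\sigma w_m))>\eta m\ge\eta^2n,
\]
contrary to Lemma~\ref{lem:gcd}. So $A$ has at most $\omega(A)$ heavy elements.

Now consider the light elements of $A\cap[x,2x]$, where $x\ge\eta N$. By Lemmas~\ref{lem:known}(i) and~\ref{lem:layers}(ii), each has regular layers of total weight at least $c_1x/2$. All these layers have depth at most $2\eta x$. By Lemma~\ref{lem:layers}(i), the total weight that a single $\fp$ supplies to these elements is
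\[
\ll\sum_{j\le2\eta x/\log\Nm\fp}\left(\frac{x}{j\log\Nm\fp}\right)^{1-\vartheta}\log\Nm\fp\ll\eta^\vartheta x .
\]
At most $[L:\bbQ]\omega(A)$ prime ideals occur. So $A\cap[x,2x]$ has $O(\eta^\vartheta\omega(A))$ light elements. Covering $[\eta N,N]$ by such intervals, we obtain
\[
|A|\le(1+\varepsilon)\omega(A),\qquad\varepsilon=O(\eta^\vartheta\log(1/\eta)).
\]

Thus $\omega(A)\ge|A|-\varepsilon N$ for every $A$. By the defect form of Hall's theorem, all but $\varepsilon N$ of the integers $n\in[\eta N,N]$ can be given distinct primes $p_n\mid u_n$. (For this and the facts used next, see \cite{Mir}.) Call a set of integers $n\ge n_0$ {\it matchable} if it admits such a choice of primes. Since $\eta$ is arbitrary, the largest matchable subset of $[n_0,N]$ has $N-o(N)$ elements.

The matchable subsets of $[n_0,N]$ are the independent sets of a transversal matroid, so every maximal one has the largest possible size. Run through $n=n_0,n_0+1,\ldots$, and put $n$ into $B$ whenever the set so obtained is matchable. Then $|B\cap[n_0,N]|=N-o(N)$. Every finite subset of $B$ is matchable and each $u_n$ has finitely many prime factors, so $B$ is matchable by compactness. This proves Theorem~\ref{thm:count}.

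\heading{5}{Proofs of Theorems~$\ref{thm:all}$ and~$\ref{thm:binary}$}

\heading{5.1}{The $abc$ inequality}

For a number field $K$ and $z\in K^\times$, put
\[
\delta_K=\frac{\log|{\rm disc}\,K|}{[K:\bbQ]},\qquad
R_K(z)=\frac1{[K:\bbQ]}\sum_{\ord_\fp z\ne0}\log\Nm\fp ,
\]
the sum being over all prime ideals. Then $R_K(zz')\le R_K(z)+R_K(z')$ and $R_K(z)\le2\hgt(z)$.

The result we assume is the case of a vanishing sum in \cite[Theorem~2.1]{Bac}.

\vspace{2mm}
\noindent
{\it For each $k$ there is $C_0(k)$ with the following property. Let $[K:\bbQ]\le k$, let $m\le k$, and let $x_1,\ldots,x_m\in K^\times$ have sum zero. Put $W=1+\delta_K+\sum_iR_K(x_i)$. If $\hgt(x_i)\le kH$ for all $i$ and $\hgt(x_i/x_j)\ge H$ for all $i\ne j$, then $H\le C_0(k)W$.}
\vspace{2mm}

\begin{lemma}\label{lem:abc}
Let $K$, the $x_i$ and $W$ be as above, with no assumption on heights. If no non-empty proper subsum of $\sum x_i$ vanishes, then $\hgt(x_i/x_j)\ll_kW$ for all $i,j$.
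\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=2$ being trivial. Dividing by $x_1$ multiplies $W$ by at most $k+1$, so we may assume that $x_1=1$. Let $H_1=\max\hgt(x_i/x_j)$, and let $l\ge k$ be an integer.

If $\hgt(x_i/x_j)\ge H_1/l$ for all $i\ne j$, then $H_1\le lC_0(l)W$. Otherwise replace a pair with $\hgt(x_i/x_j)<H_1/l$ by its sum $x'$. This increases $W$ by at most $2H_1/l+2$, and $x_i/x'$ and $x_j/x'$ have height at most $H_1/l+1$. The induction hypothesis gives $H_1\le C'(W+H_1/l)$, with $C'$ independent of $l$. It remains to fix $l>2C'$.
\end{proof}

Apply the lemma to $a_1\alpha_1^n+\cdots+a_e\alpha_e^n-w_n=0$. We obtain $c_2>0$ such that, for large $n$,
\begin{equation}\label{eq:rad}
\sum_{\fp\ {\rm good},\ \fp\mid w_n}\log\Nm\fp\ge c_2n .
\end{equation}

\heading{5.2}{Proof of Theorem~$\ref{thm:all}$}

By (\ref{eq:rad}), we now need only the layers with $j=1$. Fix a small $\eta>0$, and consider only indices that are large in terms of $\eta$. From now on call $n$ {\it heavy} if $w_n$ has a good prime factor with $\log\Nm\fp>\eta n$, and let $p_n$ be the prime below one such factor. By Lemma~\ref{lem:gcd}, the primes $p_n$ attached to heavy indices are all distinct.

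For each remaining, {\it light}, index $n$, choose a set $Q_n$ of good primes such that $(\fp,1)$ is a regular layer of $w_n$ for each $\fp\in Q_n$, and
\begin{equation}\label{eq:Qn}
\sum_{\fp\in Q_n}\log\Nm\fp\ge c_2n/2 .
\end{equation}
This is possible by (\ref{eq:rad}) and Lemma~\ref{lem:layers}(ii). If $\fp\in Q_n$ then $n\ge\eta^{-1}\log\Nm\fp$. Applying Lemma~\ref{lem:layers}(i) with $x=2^i\eta^{-1}\log\Nm\fp$, we find for each $\fp$ that
\[
\sum_{n:\,\fp\in Q_n}\frac{\log\Nm\fp}n\ll\sum_{i\ge0}(2^i/\eta)^{-\vartheta}\ll\eta^\vartheta .
\]
Let $A$ be a finite set of light indices, and let $\omega'(A)$ be the number of rational primes below $\bigcup_{n\in A}Q_n$. Dividing (\ref{eq:Qn}) by $n$ and summing gives
\begin{equation}\label{eq:expand}
|A|\le C_1\eta^\vartheta\omega'(A),
\end{equation}
with $C_1$ independent of $\eta$ and of the choice of the $Q_n$. Choose $\eta$ so that $C_1\eta^\vartheta\le\varepsilon$.

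Among the large indices for which $u_n$ is an $S$-unit, at most $|S|$ are heavy and at most $\varepsilon|S|$ are light. This proves (ii).

By (\ref{eq:expand}), Hall's theorem and compactness, the light indices can be given distinct primes $p_n$, each lying below an element of $Q_n$. Let $m\in[\varepsilon N,N]$ be heavy. The ideals above $p_m$ have $\log\Nm\fp>\eta\varepsilon N$. By Lemma~\ref{lem:gcd}, for large $N$ none of them divides $w_n$ for any other $n\in[\varepsilon N,N]$. So the primes given to the heavy and the light indices of this interval are different. This proves (i).

\heading{5.3}{Proof of Theorem~$\ref{thm:binary}$}

We are in case (II), with $\gamma=\rho_1/\rho_2$ and $\theta=-b/a$. After enlarging $T$, a good $\fp$ above $p$ divides $w_n$ if and only if $p\mid u_n$. The first part of the next lemma follows an argument of Corvaja, Rudnick and Zannier \cite{CRZ}, and the second an argument of Matthews \cite{Mat}.

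\begin{lemma}\label{lem:bin}
{\rm (i)} Uniformly for $0\le m<n$, the good primes dividing both $w_m$ and $w_n$ satisfy $\sum\log\Nm\fp=o(\sqrt n)$.

\noindent
{\rm (ii)} Let $d_\fp$ be the order of $\gamma$ modulo $\fp$. The good primes that divide some $w_n$ and have $d_\fp\le N$ satisfy $\sum d_\fp^{-1}\log\Nm\fp\ll\sqrt N$.
\end{lemma}

\begin{proof}
(i) The lattice spanned by $(n-m,0)$ and $(m,-1)$ has determinant at most $n$. For each of its vectors $(k,l)$, all the primes in question divide $\gamma^k\theta^l-1$. By Minkowski's theorem it contains independent vectors $v_1,v_2$ with $|v_1|_\infty\le|v_2|_\infty$ and $|v_1|_\infty|v_2|_\infty\le n$.

Let $\varepsilon'>0$. If $|v_1|_\infty\le\varepsilon'\sqrt n$, the sum is $O(\varepsilon'\sqrt n)$ by (\ref{eq:liou}). Otherwise $|v_2|_\infty\le\sqrt n/\varepsilon'$. Then Lemma~\ref{lem:known}(iii), with $\varepsilon'^2$ in place of $\varepsilon$, bounds the sum by $O(\varepsilon'\sqrt n)+O_{\varepsilon'}(1)$.

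(ii) Modulo such a prime, $\theta$ is a power of $\gamma$. If $d_\fp\le D$, the box principle shows that $\fp$ divides some $\gamma^k\theta^l-1$ with $0<\max(|k|,|l|)\le\sqrt D$. Hence $\sum_{d_\fp\le D}\log\Nm\fp\ll D^{3/2}$, and partial summation gives the result.
\end{proof}

To prove part (i) of the theorem, we use the notation of Section~5.2, with $C_1\eta^\vartheta\le1$. Suppose that $n$ is light, $m$ is heavy and $p_m\mid u_n$. For $\fp$ above $p_m$ we have $\eta m<\log\Nm\fp\le\eta n$, so $m<n$. Lemma~\ref{lem:bin}(i) then gives $m=o(\sqrt n)$. The ideals above $p_m$ divide $w_m$, so they have total weight $O(m)$.

Summing over $m=o(\sqrt n)$, we see that the primes attached to heavy indices contribute only $o(n)$ to the left side of (\ref{eq:rad}). So we may choose every $Q_n$ to avoid them, while keeping (\ref{eq:Qn}). The primes given to the light indices are then different from those given to the heavy ones. This proves (i).

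For (ii), it is enough to show that every non-empty set $A$ of integers in $[\varepsilon N,N]$ contains some $n$ such that $u_n$ has a prime factor dividing no other $u_m$ with $m\in A$. We can then put that term last and repeat the argument with the rest.

Suppose that $A$ has no such element. Fix $n\in A$. Every good prime factor of $w_n$ divides another $w_m$ with $m\in A$. So (\ref{eq:rad}) and Lemma~\ref{lem:bin}(i) give
\[
c_2\varepsilon N\le|A|\cdot o(\sqrt N).
\]
On the other hand, a good prime that divides two of these terms has $d_\fp\le N$, and it divides at most $2N/d_\fp$ of them. Summing (\ref{eq:rad}) over $A$ and using Lemma~\ref{lem:bin}(ii), we obtain
\[
c_2\varepsilon N|A|\ll N^{3/2}.
\]
These two inequalities are incompatible for large $N$. This proves (ii).

\heading{6}{Proof of Theorem~$\ref{thm:uniform}$}

In this section all implied constants depend only on $r$.

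Let $K=\bbQ(\rho_1,\ldots,\rho_s)$, and put $\beta_i=\rho_i/\rho_1$ and $h=1+\max_i\hgt(\beta_i)$. Since $[K:\bbQ]\le r!$ and $\beta_2$ is not a root of unity, $h\ll\max_i\hgt(\beta_i)$.

An automorphism of $K$ fixing every $\beta_i$ multiplies all the roots by the same number. That number is both a root of unity and a quotient of two roots, so it is $1$. Hence $K=\bbQ(\beta_1,\ldots,\beta_s)$. The discriminant of the minimal polynomial of $\beta_i$ gives $\delta_{\bbQ(\beta_i)}\ll h$, and $\delta$ is subadditive in composita. So $\delta_K\ll h$.

Put $v_n=u_n/\rho_1^n$, extended to all $n\in\bbZ$ by its recurrence. Let $V_n=(v_n,\ldots,v_{n+r-1})$, and let $H(n)$ be the projective height of $V_n$. There are linear forms $\ell_k$ with $v_{n+k}=\ell_k(V_n)$. Their coefficients lie in $\bbZ[\beta_1^{\pm1},\ldots,\beta_s^{\pm1}]$ and have height $O((1+|k|)h)$.

By Schmidt's theorem \cite{Schm}, there is $Z=Z(r)\ge1$ such that a non-zero complex recurrence of order at most $r$, with no quotient of distinct roots a root of unity, has at most $Z$ zeros. So any $Z+1$ of the forms $\ell_k$ include $r$ independent ones.

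Call a prime ideal of $K$ {\it ordinary} if all $\beta_i$ are units there. The other primes have $\sum\log\Nm\fp\ll h$. For ordinary $\fp$, the least order $c_\fp$ of a coordinate of $V_n$ does not depend on $n$. We say that $\fp$ {\it meets} $n$ if it is ordinary and $\ord_\fp v_n>c_\fp$. For $v_n\ne0$ put
\[
R(n)=\sum_{\fp\ {\rm meets}\ n}\log\Nm\fp .
\]
Suppose that $n\ge r-1$ and that $\fp$ meets $n$. Some $i\in[n-r+1,n]$ has $\ord_\fp v_i=c_\fp$. Then $u_n/u_i=\rho_1^{n-i}v_n/v_i$ has positive order, so the prime below $\fp$ divides $u_n$.

If $\fp$ meets $Z+1$ integers in an interval of length $x$, then $x\ge1$ and $\fp$ divides a non-zero determinant of $r$ forms $\ell_k$ with $0\le k\le x$. This forces $\log\Nm\fp\ll xh$. Consequently, in any interval of length $x$,
\begin{equation}\label{eq:meet}
\fp\mbox{ meets }O(1+xh/\log\Nm\fp)\mbox{ integers.}
\end{equation}

By Northcott's theorem, $H$ attains its minimum. Shift the index of $v_n$ so that it does so at $0$, and multiply the sequence by a constant so that one coordinate of $V_0$ is $1$. Put
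\[
x_0=1+H(0)/h,\qquad Y(n)=(x_0+|n|)h .
\]
Then $R(n)\ll H(n)\ll Y(n)$ whenever $v_n\ne0$.

\begin{lemma}\label{lem:unifrad}
For all but $O(1)$ integers $n$, we have $v_n\ne0$ and $R(n)\gg Y(n)$.
\end{lemma}

\begin{proof}
Write $v_n=\sum_ib_i(n)\beta_i^n$ with non-zero polynomials $b_i$. Solving for their coefficients from $V_0$ shows that these have height $O(x_0h)$. By Schmidt's theorem we may discard every $n$ for which a non-empty subsum vanishes. A prime with $\ord_\fp v_n\ne0$ is not ordinary, or has $c_\fp\ne0$, or meets $n$. So $R_K(v_n)\ll R(n)+x_0h$. Lemma~\ref{lem:abc}, applied to $\sum_ib_i(n)\beta_i^n-v_n=0$, gives
\[
|n|h\ll R(n)+x_0h+\log(2+|n|).
\]
This proves the lemma for $|n|\ge C_2x_0$, where $C_2$ is a suitable constant.

For the remaining range, let $\varepsilon>0$ be a small constant and put $Y_0=(1+\varepsilon x_0)h$. Cover $[-C_2x_0,C_2x_0]$ by $O(1/\varepsilon)$ intervals of length $\varepsilon x_0$. Let $A$ be the set of $n$ in one of them with $v_n\ne0$ and $R(n)<\varepsilon x_0h$. For $m,n\in A$ we have $R_K(v_m/v_n)\ll Y_0$.

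Any $r+1$ terms with indices in $A$ satisfy a non-trivial linear relation whose coefficients are minors of the forms $\ell_k$, of height $O(Y_0)$. Take a minimal vanishing subsum of its non-zero terms, divide by one of the $v_n$ in it, and apply Lemma~\ref{lem:abc}. We find two distinct indices $m,n$ among the $r+1$ with $\hgt(v_m/v_n)\le C_3Y_0$, where $C_3$ depends only on $r$. Call such indices {\it close}.

A maximal subset of $A$ with no two elements close has at most $r$ elements. So if $|A|>rZ$, some $n\in A$ is equal or close to more than $Z$ elements $m\in A$. Choose $r$ of these for which the forms $\ell_{m-n}$ are independent. Solving the equations $\ell_{m-n}(V_n/v_n)=v_m/v_n$ gives $H(n)\le C_4Y_0$, with $C_4$ independent of $\varepsilon$. But $H(n)\ge H(0)=(x_0-1)h$. With $\varepsilon=1/(2C_4)$, this forces $x_0=O(1)$.

So either each set $A$ has at most $rZ$ elements, or the whole range $|n|<C_2x_0$ contains $O(1)$ integers. The lemma follows in both cases.
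\end{proof}

If $\fp$ meets $n$ and $v_n\ne0$, then $\log\Nm\fp\ll Y(n)$. So (\ref{eq:meet}) gives, for each $\fp$ and each $Y>0$,
\begin{equation}\label{eq:load}
\sum\frac{\log\Nm\fp}{Y(n)}\ll1,
\end{equation}
where the sum is over the $n$ that $\fp$ meets with $v_n\ne0$ and $Y\le Y(n)<2Y$.

To prove (i), we may assume that $S$ is non-empty. Let $S'$ be the set of primes of $K$ above $S$. Let $A$ be the set of indices of $S$-unit terms, omitting the first $r$ terms and the exceptions in Lemma~\ref{lem:unifrad}. For $n\in A$ we have $R(n)\ge c_3Y(n)$, and every prime that meets $n$ is in $S'$. The primes with $\log\Nm\fp<c_3Y(n)/(2|S'|)$ contribute less than half of $R(n)$. For the others,
\[
\log\Nm\fp\ll Y(n)\ll|S'|\log\Nm\fp ,
\]
and for a given $\fp$ this confines $Y(n)$ to $O(\log(|S|+2))$ ranges $[Y,2Y)$. Summing $R(n)/Y(n)$ over $A$ and using (\ref{eq:load}), we obtain $|A|\ll|S|\log(|S|+2)$. This proves (i).

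Among $N$ consecutive integers, at least $N/2-1$ have $|n|\ge N/4$, and on these $Y(n)$ varies by a factor of at most $5$. Sum $R(n)/Y(n)$ over them, omitting the same $O(1)$ indices as before. By Lemma~\ref{lem:unifrad} the sum is $\gg N-O(1)$. By (\ref{eq:load}), each rational prime dividing one of the terms contributes $O(1)$. This proves (ii).

\end{document}
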